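\documentclass{amsart}

\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\ep}{\varepsilon}
\newcommand{\bone}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\bott}{bott}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
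\theoremstyle{definition}
\newtheorem{question}[thm]{Question}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\title{On continuous families of almost commuting unitary matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{47A05, 15A27, 46L05, 46L85.}

\begin{document}

\begin{abstract}
Two almost commuting unitary matrices with zero winding number are close to commuting ones. We determine the cost of choosing the commuting matrices continuously. For a family of $n\times n$ pairs with commutators at most $\delta$ over a compact space of dimension $d$, we find a continuous commuting family within distance $C(\min\{n,d+1\}\,\delta)^{1/2}$. Both the exponent of $\delta$ and the dependence on $n$ and $d$ are optimal. The method also gives a square root estimate in every unital $C^*$-algebra, with an index term that vanishes if the algebra has stable rank one and the Bott class is zero.
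\end{abstract}

\maketitle

\section{Introduction}
The problem of Halmos \cite{Halmos} on almost commuting operators has the following quantitative form.
\begin{question}\label{question}
Let $\mathcal C$ be a class of unital $C^*$-algebras. Suppose that $x,y\in A\in\mathcal C$ are contractions of a prescribed type with $\|[x,y]\|\le\delta$. How far, in terms of $\delta$ and $\mathcal C$ alone, can $(x,y)$ be from the commuting pairs of that type in $A$?
\end{question}

For Hermitian matrices of arbitrary size, Lin \cite{Lin} proved that the distance tends to zero with $\delta$. Friis and R{\o}rdam \cite{FR} gave a short proof that also covers $C^*$-algebras of stable rank one. The sharp rate $\delta^{1/2}$ for matrices is due to Kachkovskiy and Safarov \cite{KS}. Their estimate holds in all algebras of real rank zero after adding an index term, which measures how far the translates of $x+iy$ are from the identity component of the invertible group.

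Our main concern is the class of algebras $C(X,\mathrm M_n(\bC))$ with $\dim X\le d$. In this case the matrices depend on $d$ parameters, and Question \ref{question} asks for commuting approximants that depend on them continuously. The norm of a matrix function will always be the supremum of its operator norms.

\subsection{Families of almost commuting unitaries: overview and the main results}\hfill\newline

Voiculescu \cite{Voiculescu} showed that almost commuting unitary matrices can be far from commuting ones. For $u,v\in\U(n)$ with $\|[u,v]\|<2$, the obstruction is the winding number $w(u,v)$ of the closed curve $t\mapsto\det(tuv+(1-t)vu)$, $t\in[0,1]$; see \cite{EL}. Eilers, Loring and Pedersen \cite{ELP} and Gong and Lin \cite{GL} proved that there is no other obstruction, and \cite{GL} also treats certain simple algebras of real rank zero and stable rank one. The first rate, $C\|[u,v]\|^{2/15}$ for matrices with $w(u,v)=0$, was obtained by Dor-On, Hall and Kachkovskiy \cite{DHK}. Herrera \cite{Herrera} obtained the exponent $1/8$ by a method that preserves symmetries. These estimates concern one pair at a time. For families over an interval, a qualitative result with constants depending on $n$ appears in \cite[Section 5]{Lin_diag}.

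We prove the sharp estimate for any number of parameters. The setting of \cite{DHK} is the case where $X$ is a point.

\begin{thm}\label{th_main}
There is an absolute constant $C$ with the following property. Let $X$ be a compact Hausdorff space of covering dimension at most $d$. Let $u,v\colon X\to\U(n)$ be continuous, with $\|[u,v]\|<2$ and $w(u(x),v(x))=0$ for all $x$. Then there are continuous $u',v'\colon X\to\U(n)$ such that
$$
[u',v']=0,\qquad \|u-u'\|+\|v-v'\|\le C\min\{n,d+1\}^{1/2}\,\|[u,v]\|^{1/2}.
$$
\end{thm}

\begin{thm}\label{th_lower}
There is an absolute constant $c>0$ with the following property. Let $d\ge0$, $0<\delta\le1$ and $n\ge25/\delta$. Then there is a family $(u,v)$ as in Theorem \ref{th_main}, with $\|[u,v]\|\le\delta$, such that every continuous commuting family of unitaries $(u',v')$ satisfies
$$
\|u-u'\|+\|v-v'\|\ge c\min\bigl\{1,\ (d+1)^{1/2}\delta^{1/2}\bigr\}.
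$$
\end{thm}

Thus, for $d$-parameter families of arbitrary size with zero winding number, the answer to Question \ref{question} is $\min\{1,\sqrt{(d+1)\delta}\}$ up to absolute constants. The choice $\delta=25/n$ shows that the factor $\min\{n,d+1\}^{1/2}$ is also of the right order. One may take for $X$ the set of all pairs in $\U(n)$ with $\|[u,v]\|\le\delta$ and $w(u,v)=0$. It follows that a single continuous rule produces commuting approximants with error $C\sqrt{n\delta}$, and that no continuous rule achieves a factor of smaller order than $\sqrt n$.

Most of the proof works in any unital $C^*$-algebra $A$. There the winding number is replaced by the Bott class $\bott(u,v)\in K_0(A)$, defined when $\|[u,v]\|$ is at most an absolute constant $\delta_0$. In Subsection \ref{ss_bott} we define an index term $\rho(u,v)$ modelled on that of \cite{KS}.

\begin{thm}\label{th_cstar}
Let $u,v$ be unitaries in a unital $C^*$-algebra $A$. Let $r$ be the infimum of $\|u-u'\|+\|v-v'\|$ over commuting unitaries $u',v'\in A$ whose joint spectrum is nowhere dense in $\bT^2$. Then
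$$
c\bigl(\|[u,v]\|+\rho(u,v)\bigr)\le r\le C\bigl(\|[u,v]\|^{1/2}+\rho(u,v)\bigr)
$$
with absolute constants $c,C>0$. If $A$ has stable rank one and $\bott(u,v)=0$, then $\rho(u,v)=0$, so that $r\le C\|[u,v]\|^{1/2}$.
\end{thm}

We now outline the proof of Theorem \ref{th_main}. Near a point $\lambda\in\bT^2$, and after magnification by a factor $N$, the pair $(u,v)$ looks like one almost normal operator. Roughly speaking, a \emph{filling} is a modification of this operator near $\lambda$ that makes it the direct sum of a normal operator and a unitary. The filling is \emph{empty} if the normal summand is absent. The precise notion, which has a tolerance $\eta$, is Definition \ref{def_filling}. The proof consists of a local statement and a global one.

\begin{lem}\label{lemma_filling}
For every $\eta>0$ there is $\eta'\in(0,\eta]$ such that the following holds. Let $u,v$ be as in Theorem \ref{th_main}, and let $N\ge1/\eta'$ be an integer with $\min\{n,d+1\}N^2\|[u,v]\|\le\eta'$. Then $(u,v)$ has an $\eta$-filling of scale $N$ in $C(X,\mathrm M_n(\bC))$ at every $\lambda\in\bT^2$.
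\end{lem}

\begin{thm}\label{th_global}
There are absolute constants $\eta,C>0$ such that the following holds. Let $u,v$ be unitaries in a unital $C^*$-algebra $A$, and let $N\ge1/\eta$ be an integer with $N^2\|[u,v]\|\le\eta$. Suppose that $(u,v)$ has an $\eta$-filling of scale $N$ at every $\lambda\in\bT^2$. Then there are unitaries $u',v'\in A$ with
$$
[u',v']=0,\qquad\|u-u'\|+\|v-v'\|\le C/N.
$$
If the fillings are empty, then $(u',v')$ can be chosen with nowhere dense joint spectrum.
\end{thm}

{\noindent\bf Proof of Theorem \ref{th_main}.} Take $\eta$ from Theorem \ref{th_global} and $\eta'$ from Lemma \ref{lemma_filling}. We may assume that $\ep:=\min\{n,d+1\}\|[u,v]\|$ is positive. Let $N=\lfloor(\eta'/\ep)^{1/2}\rfloor$. If $N\ge1/\eta'$, the two results give the claim. Otherwise $\ep$ is bounded below by an absolute constant, and we take $u'=v'=\bone$.\qed\hfill\newline

Three features of the argument deserve comment.
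\begin{enumerate}
\item Friis and R{\o}rdam \cite{FR} use invertible approximants to make holes in the spectrum and push it onto a grid, where Loring's stability theorem for graphs \cite{Loring_book} applies. Holes are also used in \cite{KS}. For the related use of the Bott class on surfaces, see \cite{Loring,ELP,HL}. Empty fillings are our version of this idea. For $d\ge2$ holes are not available, because invertible matrix functions need not be dense. We therefore allow each hole to contain an exactly normal operator.
\item The factor $\min\{n,d+1\}$ comes from a dichotomy. At each parameter value, either many dimensions are available near $\lambda$ and the space of fillings is highly connected, or there is a spectral gap and that space is contractible. Michael's selection theorem \cite{Michael} then applies. The gap is decoupled by a Fourier cutoff, as in \cite{Hastings}. The connectivity estimate is in the spirit of Harris's proof of Bott periodicity \cite{Harris}.
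\item The grid has $N^2$ cells, and errors must not accumulate over them. We correct all cells of a given dimension at once, through a completely positive functional calculus. That calculus comes from a commuting dilation with slowly varying weights, a device related to the absorption theorem of \cite{Davidson}.
\end{enumerate}
Neither Lin's theorem nor the estimate of \cite{KS} is used. Theorem \ref{th_global} is proved by contradiction, so we do not obtain a numerical value for the constant in Theorem \ref{th_main}. We also do not claim that its bound is attained for every triple $(n,d,\delta)$ with $n\delta$ small.

\subsection{Structure of the paper}\hfill\newline

Section \ref{s_prelim} contains two perturbation lemmas, the Bott projection, and the functional calculus. In Section \ref{s_fillings} we define fillings, prove Lemma \ref{lemma_filling}, deduce Theorem \ref{th_cstar} from Theorem \ref{th_global}, and prove Theorem \ref{th_lower}. Section \ref{s_global} proves Theorem \ref{th_global}; it uses only Definition \ref{def_filling} from Section \ref{s_fillings}. The connectivity estimate is in Appendix \ref{appendix}.

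\section{Preliminaries}\label{s_prelim}
The letters $C,c$ and the symbol $O(\cdot)$ refer to positive absolute constants. Homomorphisms are $*$-homomorphisms, and u.c.p.\ stands for unital completely positive. We write $|x|=(x^*x)^{1/2}$, also for rectangular matrices over a $C^*$-algebra. Polar decompositions and spectral projections are taken in the bidual.

\subsection{Polar decompositions and averaging}\hfill\newline

The first lemma is a standard device; compare \cite[Lemma 2.2]{KR}.
\begin{lem}\label{lemma_polar}
Let $x$ and $K\ge0$ be matrices over a unital $C^*$-algebra $D$ with $x^*x\ge K^2/2$, and let $x=V|x|$ be the polar decomposition. Then $VK$ has entries in $D$, depends continuously on $(x,K)$, and satisfies
$$
(VK)^*(VK)=K^2,\qquad \|VK-x\|\le\|K^2-x^*x\|^{1/2}.
$$
If $K^2-x^*x$ has entries in a closed ideal of $D$, then so does $VK-x$.
\end{lem}
\begin{proof}
The matrix $x(\ep+|x|)^{-1}K$ has entries in $D$ and is continuous in $(x,K)$. It differs from $VK$ by $\ep V(\ep+|x|)^{-1}K$, whose norm is at most $\sqrt2\,\ep$. Since $\ker|x|\subset\ker K$, we have $V^*VK=K$. The remaining claims follow from $|VK-x|^2\le(K-|x|)^2$ and $\|K-|x|\|\le\|K^2-x^*x\|^{1/2}$.
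\end{proof}

\begin{lem}\label{lemma_average}
Let $u,v,u_1,v_1\in A$ be unitaries with $[u_1,v_1]=0$, and let $L\in\bN$. Suppose that $\|u^jv^k-u_1^jv_1^k\|\le1/2$ for $0\le j,k<L$. Then there is a unitary $W\in A$ with
$$
\|u-Wu_1W^*\|+\|v-Wv_1W^*\|\le C\bigl(L^{-1}+L\|[u,v]\|\bigr).
$$
\end{lem}
\begin{proof}
Let $a=L^{-2}\sum_{0\le j,k<L}u^jv^kv_1^{-k}u_1^{-j}$, so that $\|a-\bone\|\le1/2$. Shifting the indices of summation gives
$$
\|ua-au_1\|\le2/L,\qquad\|va-av_1\|\le2/L+L\|[u,v]\|.
$$
Hence $a^*a$ commutes with $u_1$ and $v_1$ up to twice these errors. Its spectrum lies in $[1/4,1]$, so by the Cauchy integral formula the same holds for $|a|^{-1}$, up to a constant factor. Take $W=a|a|^{-1}$.
\end{proof}

\subsection{The Bott projection and the index term}\label{ss_bott}\hfill\newline

For unitaries $u,v\in A$ with $\delta=\|[u,v]\|$, put
$$
M=\begin{pmatrix}\bone-\re u-\re v&\im u-i\im v\\ \im u+i\im v&\re u+\re v-\bone\end{pmatrix}.
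$$
With $a=\bone-\re u$ and $b=\bone-\re v$, a computation gives $M^2=\diag(q,q)+O(\delta)$, where $q=\bone+ab+ba$. Moreover, $ab+ba=(\bone-u)^*b(\bone-u)+O(\delta)$ and $b\ge0$. Thus $q\ge1/2$ and $M^2\ge1/2$ whenever $\delta\le\delta_0$, for a small absolute $\delta_0$. In that case we set
$$
e(u,v)=\tfrac12(\bone+M|M|^{-1})\in\mathrm M_2(A),\qquad\bott(u,v)=[e(u,v)]-[\bone]\in K_0(A).
$$
\begin{lem}\label{lemma_bott}
If $\delta_0$ is small enough, the projection $e=e(u,v)$ has the following properties.
\begin{itemize}
\item[$(i)$] $\|e_{11}+e_{22}-\bone\|\le C\delta$.
\item[$(ii)$] Let $(U,V)$ be a unitary pair of matrices over $A$ with $\|[U,V]\|\le\delta_0$, and let $S$ be a column over $A$. Then, with $S$ acting diagonally,
$$\|e(U,V)S-Se(u,v)\|\le C(\|US-Su\|+\|VS-Sv\|).$$
\item[$(iii)$] For scalars $u=\exp(i\alpha_1)$, $v=\exp(i\alpha_2)$ and $\alpha=\alpha_1+i\alpha_2$,
$$
e=\begin{pmatrix}0&\bar\alpha/2\\ \alpha/2&1\end{pmatrix}+O(|\alpha|^2).
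$$
The first column of $e$ vanishes only at $u=v=1$, and $e\colon\bT^2\to\bC P^1$ has degree $\pm1$.
\item[$(iv)$] For $u,v\in\U(n)$, we have $\rank e-n=\pm w(u,v)$, with a universal sign.
\end{itemize}
\end{lem}
\begin{proof}
Claim (i) follows from $M|M|^{-1}=M\diag(q,q)^{-1/2}+O(\delta)$. For (ii), the estimate is immediate for $M$ in place of $e$, and it passes to $e$ through the Riesz integral. Claim (iii) is a direct calculation; the degree is $\pm1$ because $\diag(0,1)$ is a regular value with one preimage.

Exel and Loring \cite{EL} prove (iv), for small $\delta$, with another rank one projection over $\bT^2$ of degree $\pm1$. That projection or its complement is homotopic to ours. A sequence of pairs with $\delta\to0$ defines a homomorphism from $C(\bT^2)$ to $\prod\mathrm M_{n_\nu}(\bC)/\bigoplus\mathrm M_{n_\nu}(\bC)$, so the corresponding ranks eventually agree along any such sequence. This gives (iv).
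\end{proof}

For $\lambda\in\bT^2$, let $e_\lambda=e(\bar\lambda_1u,\bar\lambda_2v)$, and let $s_\lambda\in e_\lambda A^2$ be its first column. By (iii), $s_\lambda$ plays the role of a coordinate that vanishes only at $\lambda$. Call $t\in e_\lambda A^2$ \emph{invertible} if $a\mapsto ta$ is a bijection from $A$ onto $e_\lambda A^2$. Define
\begin{equation}\label{eq_rho}
\rho(u,v)=\sup_{\lambda\in\bT^2}\min\bigl\{1,\ \dist(s_\lambda,\{t\in e_\lambda A^2\colon t\text{ is invertible}\})\bigr\}.
\end{equation}
The distance to the empty set is infinite, and we put $\rho(u,v)=1$ if $\delta>\delta_0$.

\subsection{Functional calculus on a large torus}\label{ss_calculus}\hfill\newline

In this subsection and in Section \ref{s_global}, the algebras, the maps and an integer $N\ge3$ depend on a suppressed index $\nu\to\infty$. We write $a\approx b$ if $\|a-b\|\to0$, and we discard finitely many $\nu$ when necessary.

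Let $Y=(\bR/N\bZ)^2$, with its flat metric. We identify $Y$ with $\bT^2$ by $t_j\mapsto\exp(2\pi it_j/N)$. Let $Y_0\subset Y_1\subset Y_2=Y$ be the skeleta of the unit grid. Each open $k$-cell $\sigma$ is a copy of $Q_k=(0,1)^k$. For $g\in C_0(Q_k)$, we denote by $g_\sigma\in C(Y_k)$ its copy on $\sigma$, extended by zero.

A sequence of functions on $Y_k$ is \emph{admissible} if it has a bound and a modulus of continuity independent of $\nu$. A sequence of u.c.p.\ maps $\Phi\colon C(Y_k)\to D$ is \emph{almost multiplicative} if $\Phi(fg)\approx\Phi(f)\Phi(g)$ for all admissible $f,g$. Relations of this kind are automatically uniform over families with a common bound and modulus of continuity, since one can pick the worst member for each $\nu$.

We will use the following fact twice. Both $\sum x_\sigma x_\sigma^*$ and $\sum x_\sigma^*x_\sigma$ are averages over choices of signs, and therefore
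\begin{equation}\label{eq_signs}
\text{the row and the column with entries $x_\sigma$ have norm at most }\max_{\pm}\Bigl\|\sum\pm x_\sigma\Bigr\|.
\end{equation}

\begin{lem}\label{lemma_rows}
Let $\Phi\colon C(Y_k)\to D$ be almost multiplicative. Fix $\gamma\in C_c(Q_k)$ with $0\le\gamma\le1$, and let $R$ be the row $(\Phi(\gamma_\sigma))_\sigma$, indexed by the $k$-cells. Then $\|R\|\le1$ and
$$
R^*R\approx\diag\Phi(\gamma_\sigma^2),\qquad\Phi(f)R\approx R\diag\Phi(f),\qquad R\,\diag(\Phi(F_\sigma))R^*\approx\Phi\Bigl(\sum\gamma_\sigma^2F_\sigma\Bigr)
$$
for admissible $f$ and uniformly bounded families $F_\sigma\in C(Y_k)$.
\end{lem}
\begin{proof}
Write $\Phi=S^*\pi(\cdot)S$ by Stinespring's theorem, and let $\Gamma$ be the row $(\pi(\gamma_\sigma))_\sigma$. Then $\|\Gamma\|\le1$ and $R=S^*\Gamma\diag S$. The functions $g=\sum\pm\gamma_\sigma$ are admissible, and $\|\pi(g)S-S\Phi(g)\|^2=\|\Phi(g^2)-\Phi(g)^2\|$. By \eqref{eq_signs},
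$$
SR\approx\Gamma\diag S,\qquad(\diag S)R^*\approx\Gamma^*S.
$$
Also $S\Phi(f)\approx\pi(f)S$. The three relations now follow from the same relations for $\pi$ and $\Gamma$, which are exact.
\end{proof}

\begin{lem}\label{lemma_dilation}
Let $u,v\in A$ be unitaries with $\|[u,v]\|\le\delta$, where $\delta>0$ and $N^2\delta\to0$. There are commuting unitary matrices $U,V$ over $A$ and a column $S$ with $S^*S=\bone$ such that
\begin{equation}\label{eq_dilation}
\|US-Su\|+\|VS-Sv\|\le C\delta^{1/2}.
\end{equation}
The map $\Phi(f)=S^*f(U,V)S$ is almost multiplicative on $C(Y)$.
\end{lem}
\begin{proof}
Let $q=\lceil\delta^{-1/2}\rceil\ge2$ and $a_j=(2/q)^{1/2}\sin(\pi j/q)$. Let $S$ be the column $(a_ju^j)_{0\le j<q}$. Let $U$ be the cyclic shift, $(U\xi)_j=\xi_{j+1}$, and let $V=\diag(v,\dots,v)$. Since $a_0=a_q=0$, we have $\|US-Su\|^2=\sum(a_{j+1}-a_j)^2\le2\pi^2/q^2$. Also $\|VS-Sv\|\le q\delta$. This proves \eqref{eq_dilation}.

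The projection $P=SS^*$ therefore commutes with $U$ and $V$ up to $o(1/N)$. It suffices to show that $[P,f(U,V)]\approx0$ for admissible $f$. We use the operator Bernstein inequality \cite{AP}: for a trigonometric polynomial $p$ and unitaries $U_1,U_2$,
$$
\|p(U_1)-p(U_2)\|\le C\deg p\,\|p\|_\infty\|U_1-U_2\|.
$$
Taking $U_1=U$ and $U_2=(2P-\bone)U(2P-\bone)$ gives $\|[P,p(U)]\|\le C\deg p\,\|p\|_\infty\|[P,U]\|$, and likewise for $V$. As $m\to\infty$, an admissible function of one variable is approximated, uniformly in $\nu$, by its Fej\'er means of degree $mN$. This settles the case of one variable.

In general, fix $m$ and choose a partition of unity $\sum_jg_j^2=1$ on $\bR/N\bZ$, where $g_j$ is the translate by $j/m$ of a fixed Lipschitz function supported in $[-1/m,1/m]$. Put $f_j=f(j/m,\cdot)$. Then $f(U,V)$ differs from $\sum_jg_j(U)f_j(V)g_j(U)$ by at most the modulus of continuity of $f$ at $1/m$. The row $(g_j(U))_j$ has norm one. By the Leibniz rule and \eqref{eq_signs}, the commutator of the last sum with $P$ has norm at most
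$$
\max_j\|[P,f_j(V)]\|+2\|f\|_\infty\max_\pm\Bigl\|\Bigl[P,\sum\pm g_j(U)\Bigr]\Bigr\|.
$$
This tends to zero by the case of one variable. Finally, let $m\to\infty$.
\end{proof}

\section{Fillings and topological obstructions}\label{s_fillings}

\subsection{Definition of a filling}\hfill\newline

Let $\bD$ be the open unit disk with coordinate $y$, and let $h(y)=1-|y|^2$. The functions $h$ and $yh$ generate $C_0(\bD)$. Given unitaries $u,v\in A$ with $\|[u,v]\|\le\delta_0$, a point $\lambda\in\bT^2$ and $N\in\bN$, write
$$
e=e_\lambda,\qquad z=Ns_\lambda,\qquad\zeta(z)=z\max\{|z|,1/4\}^{-1},
$$
and let $\iota_0$ be the second column of $e$. Near $\lambda$, the column $\iota_0$ approximately identifies $A$ with $eA^2$.

\begin{dfn}\label{def_filling}
An \emph{$\eta$-filling of scale $N$ at $\lambda$} consists of a contraction $T\in eA^2$ and a homomorphism $\theta\colon C_0(\bD)\to A$ with the following properties.
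\begin{itemize}
\item[(F1)] The column $b=T-\zeta(z)$ satisfies $b\,g(|z|)=b=g(|z^*|)\,b$ for every continuous $g$ equal to $1$ on $[0,1/2]$.
\item[(F2)] Each of the following has norm at most $\eta$:
$$
\bone-T^*T-\theta(h),\qquad e-TT^*-\iota_0\theta(h)\iota_0^*,\qquad T\theta(h)-\iota_0\theta(yh).
$$
\end{itemize}
The filling is \emph{empty} if $\theta=0$.
\end{dfn}

\subsection{Proof of Lemma \ref{lemma_filling}}\hfill\newline

Put $\mu=\min\{n,d+1\}$ and $\delta=\|[u,v]\|$. In this subsection, $o(1)$ denotes a term whose norm tends to zero with $\eta'$, uniformly in all other data. Let
$$
\Lambda=16z^*z,\qquad\Lambda'=16zz^*.
$$
By Lemma \ref{lemma_bott}(iv), $\rank e(x)=n$. Hence $\Lambda(x)$ and $\Lambda'(x)|_{\ran e(x)}$ have the same eigenvalues, with multiplicities. From $s_\lambda^*s_\lambda=e_{11}$, $s_\lambda s_\lambda^*=e-\iota_0\iota_0^*$ and $\iota_0^*\iota_0=e_{22}$ we obtain
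\begin{equation}\label{eq_intertwine}
\Lambda'\iota_0-\iota_0\Lambda=16N^2\iota_0(\bone-e_{11}-e_{22})=O(N^2\delta).
\end{equation}

\emph{Step 1: the dichotomy.} Let $\beta=1/(2\mu+2)$ and
$$
\ell(x)=\min\{t\ge1\colon\dist(t,\spec\Lambda(x))\ge\beta\}.
$$
The condition in braces is closed in $(x,t)$, so $\ell$ is lower semicontinuous. Define the spectral subspaces
$$
G(x)=\{\Lambda<\min(\ell,2)\},\qquad H(x)=\{\Lambda<\min(\ell,4)\},\qquad H'(x)=\{\Lambda'<\min(\ell,4)\}\cap\ran e,
$$
where everything is evaluated at $x$. Then $G\subset H$ and $\dim H=\dim H'$. Since $\ell\ge1$, the matrix $\zeta(z)$ maps $H$ into $H'$ and maps $H^\perp$ unitarily onto $\ran e\ominus H'$. We claim that, for each $x$,
\begin{equation}\label{eq_dichotomy}
G(x)=H(x)\quad\text{or}\quad\dim G(x)>d.
\end{equation}
The first alternative holds if $\ell(x)\le2$. Otherwise, each of the $\mu+1$ disjoint intervals $(1+2j\beta,1+2(j+1)\beta)$, $0\le j\le\mu$, contains an eigenvalue of $\Lambda(x)$. Then $n\ge\dim G(x)>\mu$, which forces $\mu=d+1$.

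\emph{Step 2: an isometry from $G$ into $H'$.} Fix a Schwartz function $f$ with integral one whose Fourier transform is supported in $[-1,1]$. Put
$$
\iota_1=\int_\bR\exp(it\Lambda')\,\iota_0\exp(-it\Lambda)\,\beta f(\beta t)\,dt.
$$
By \eqref{eq_intertwine}, $\|\iota_1-\iota_0\|\le CN^2\delta/\beta\le C\eta'$. This is the only estimate in which $\mu$ enters. The matrix elements of $\iota_1$ between eigenvalues that differ by more than $\beta$ vanish. Hence $\iota_1(x)$ intertwines the spectral projections of $\Lambda(x)$ and $\Lambda'(x)$ for $[0,\ell(x))$.

Fix $g\in C_c^\infty(\bR)$ with $g=1$ on $[0,3]$ and $g=0$ on $[4,\infty)$. Put
$$
K=\min\{\bone,(3-\Lambda)_+\},\qquad r=g(\Lambda')\iota_1K.
$$
Fourier inversion and \eqref{eq_intertwine} give $g(\Lambda')\iota_1=\iota_0g(\Lambda)+o(1)$. Also $\iota_0^*\iota_0=\bone-\Lambda/(16N^2)+O(\delta)$. So on the subspace $\{\Lambda<3\}$ the matrix $g(\Lambda')\iota_1$ equals $\iota_0+o(1)$ and is isometric up to $o(1)$. For small $\eta'$, it follows that $r^*r\ge K^2/2$ and $r^*r=K^2+o(1)$.

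Let $\iota(x)$ be the partial isometry in the polar decomposition of $r(x)$. By Lemma \ref{lemma_polar},
\begin{equation}\label{eq_iota}
\iota K\text{ is continuous on }X,\qquad\iota K=\iota_0K+o(1).
\end{equation}
On $G$, the matrix $K$ is the identity and $\iota$ is isometric. The range of $r$ lies in $\{\Lambda'<4\}\cap\ran e$, and $r$ intertwines the spectral projections for $[0,\ell)$. The same is then true of $\iota$, so $\iota G\subset H'$.

\emph{Step 3: a continuous selection.} Let $\cS(x)$ be the set of $2n\times n$ matrices $T=\zeta(z(x))+b$ such that $b$ maps $H(x)$ into $H'(x)$, vanishes on $H(x)^\perp$, and
\begin{equation}\label{eq_solution}
\bone-T^*T=a,\qquad e-TT^*=\iota a\iota^*
\end{equation}
at the point $x$, for some $a\ge0$ with range in $G(x)$. Extend $\iota|_G$ to a unitary from $H$ onto $H'$, and restrict $T$ to $H$. This identifies $\cS(x)$ isometrically with the set
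\begin{equation}\label{eq_N}
\cN(m,l)=\{t\in\mathrm M_{m+l}(\bC)\colon t^*t=tt^*\le\bone,\ \ran(\bone-t^*t)\subset\bC^m\oplus0\},
\end{equation}
where $m=\dim G(x)$ and $m+l=\dim H(x)$. By \eqref{eq_dichotomy} and Lemma \ref{lemma_connectivity}, each $\cS(x)$ is nonempty and $(d-1)$-connected.

We use Michael's theorem \cite[Theorem 1.2]{Michael}. It states that a lower semicontinuous set-valued map on a paracompact space of dimension at most $d$ has a continuous selection, provided that its values are nonempty, closed, $(d-1)$-connected subsets of a complete metric space and form an equi-$LC^{d-1}$ family. For the last condition it suffices that, for every $\ep>0$, there be $\ep'>0$ such that in each value every subset of diameter less than $\ep'$ contracts within a subset of diameter less than $\ep$. This holds here. Indeed, up to isometry there are only finitely many sets $\cS(x)$, and each is compact and semialgebraic, hence triangulable.

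It remains to check lower semicontinuity. Let $T_0=\zeta(z(x_0))+b_0\in\cS(x_0)$ and $a_0=\bone-T_0^*T_0$. Choose continuous real functions $f_1$ and $f_2$ with compact supports in $[0,\min(\ell(x_0),2))$ and $[0,\min(\ell(x_0),4))$, respectively, each equal to $1$ at the eigenvalues of $\Lambda(x_0)$ in its interval. Put
$$
\tilde a=f_1(\Lambda)a_0f_1(\Lambda),\qquad\tilde b=ef_2(\Lambda')b_0f_2(\Lambda),\qquad\tilde T=\zeta(z)+\tilde b.
$$
Since $\ell$ is lower semicontinuous, $\tilde a(x)$ and $\tilde b(x)$ satisfy the support conditions in the definition of $\cS(x)$ for $x$ near $x_0$. The functions $\tilde T$, $\tilde a$ and $\iota\tilde a\iota^*=(\iota K)\tilde a(\iota K)^*$ are continuous. Hence $\tilde T(x)\to T_0$ as $x\to x_0$, and $(\tilde T,\tilde a)$ satisfies \eqref{eq_solution} with errors tending to zero. By compactness, in each of the finitely many models \eqref{eq_N} an approximate solution is close to an exact one. Thus $\dist(\tilde T(x),\cS(x))\to0$, and so $\dist(T_0,\cS(x))\to0$.

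We obtain a continuous function $T$ with $T(x)\in\cS(x)$ for all $x$. It satisfies (F1), because $|z|<1/2$ on $H$ and $|z^*|<1/2$ on $H'$.

\emph{Step 4: the homomorphism.} Let $a=\bone-T^*T$. Equation \eqref{eq_solution} gives $Ta=\iota a\iota^*T$ and $T^*\iota a=aT^*\iota$. Hence, at each $x$, the matrix $\iota^*T$ restricts to an operator $t$ on $\ran a$ with $t^*t=tt^*=\bone-a$. In particular $t$ is normal and $\|t\|<1$. For $F\in C_0(\bD)$, let $\theta(F)(x)$ be $F(t)$ on $\ran a(x)$ and zero on its orthogonal complement. Then
$$
\theta(h)=a,\qquad\theta(yh)=\iota^*Ta=(\iota Ka)^*T.
$$
These functions are continuous, so $\theta$ is a homomorphism into $C(X,\mathrm M_n(\bC))$. The expressions in (F2) vanish if $\iota_0$ is replaced by $\iota$. The values of $\theta$ are supported in $G$, so \eqref{eq_iota} gives (F2) once $\eta'$ is small enough.\qed

\subsection{Proof of Theorem \ref{th_cstar}}\hfill\newline

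Write $\delta=\|[u,v]\|$ and $\rho=\rho(u,v)$. We first show that empty fillings exist whenever $N\rho<1/4$. Fix $\lambda$. There is an invertible $t\in eA^2$, and $W=t|t|^{-1}$ satisfies $W^*W=\bone$ and $WW^*=e$. The invertible elements of $eA^2$ are exactly those in $W\,\mathrm{GL}(A)$. Hence $\dist(W^*z,\mathrm{GL}(A))<1/4$.

R{\o}rdam's theorem \cite[Theorem 2.2]{Rordam} states that, if $a=V|a|$ and $\dist(a,\mathrm{GL}(A))<\alpha$, then some unitary in $A$ agrees with $V$ on the spectral subspace $\{|a|>\alpha\}$. Apply it to $a=W^*z$ and $\alpha=1/4$, and multiply the resulting unitary by $W$. We get $T$ with $T^*T=\bone$ and $TT^*=e$ that agrees with $\zeta(z)$ on $\{|z|>1/4\}$. Both $T$ and $\zeta(z)$ intertwine the spectral projections of $|z|$ and $|z^*|$ for $(1/4,\infty)$. Therefore (F1) holds, and (F2) holds with $\theta=0$ and no error.

Let $\ep>\delta^{1/2}+\rho$ and $N=\lfloor\min\{\eta^{1/2},1/4\}/\ep\rfloor$, with $\eta$ from Theorem \ref{th_global}. If $N\ge1/\eta$, that theorem gives $r\le C\ep$. Otherwise the pair $(\bone,\bone)$ gives the same bound. This proves the upper estimate.

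For the lower estimate, let $(u',v')$ be a commuting pair with nowhere dense joint spectrum at distance $r'$ from $(u,v)$. Then $\delta\le2r'$, and we may assume that $r'$ is small. Fix $\lambda$. After multiplying $u'$ and $v'$ by scalars arbitrarily close to $1$, we may assume that $\lambda$ is not in their joint spectrum. The corresponding column $s'_\lambda\in e'_\lambda A^2$ is then invertible, by Lemma \ref{lemma_bott}(iii). Lemma \ref{lemma_bott}(ii) with $S=\bone$ gives $\|e_\lambda-e'_\lambda\|\le Cr'<1$. Thus $e_\lambda s'_\lambda$ is invertible in $e_\lambda A^2$ and lies within $Cr'$ of $s_\lambda$. Hence $\rho\le Cr'$.

Finally, suppose that $A$ has stable rank one and $\bott(u,v)=0$. Then $[e_\lambda]=[\bone]$ for all $\lambda$, by homotopy. Cancellation of projections \cite[Proposition 6.5.1]{Blackadar} gives a column $W$ with $W^*W=\bone$ and $WW^*=e_\lambda$. Since $W\,\mathrm{GL}(A)$ is dense in $e_\lambda A^2$, we have $\rho=0$.\qed

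\subsection{Proof of Theorem \ref{th_lower}}\hfill\newline

We begin with one pair. Let $\sigma_1,\sigma_2$ be Pauli matrices, and choose $t\in(0,\pi/4]$ with $2\sin^2t=\delta$. Put
$$
u=\exp(it\sigma_1)\oplus(-\bone_{n-2}),\qquad v=\exp(it\sigma_2)\oplus(-\bone_{n-2}).
$$
Then $\|[u,v]\|=\delta$, and $w(u,v)=0$ by continuity in $t$. Suppose that a commuting pair $(u',v')$ is at distance $r\le1/2$. It has a common unit eigenvector whose $u'$-eigenvalue is within $r$ of $\exp(it)$. The component $\xi$ of this vector in $\bC^2$ has norm at least $1/2$. For one of $j=1,2$ we have $|\langle\sigma_j\xi,\xi\rangle|^2\le\|\xi\|^4/2$, and therefore
$$
r\ge\dist(\exp(it\sigma_j)\xi,\bC\xi)\ge\|\xi\|\sin t/\sqrt2\ge\delta^{1/2}/4.
$$
This proves the theorem if $d\le1$, or if $\delta$ exceeds a fixed positive constant.

Now let $d\ge2$ and let $\delta$ be small. Put $k=\lceil2\pi/\delta\rceil$ and $m=\min\{k,\lfloor d/2\rfloor\}$, and let $L$ be the tautological line bundle over $X=\bC P^m$. A bundle of rank $k$ over a complex of dimension $2m$ embeds into the trivial bundle of rank $k+m$. Since $n\ge3k$, the trivial bundle of rank $n$ splits orthogonally as $(L\otimes\bC^k)\oplus\bC^k\oplus E$. Let $\Omega,\Sigma\in\U(k)$ be Voiculescu's clock and shift matrices, and set
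$$
u=(\bone\otimes\Omega)\oplus\Omega^*\oplus\bone,\qquad v=(\bone\otimes\Sigma)\oplus\Sigma\oplus\bone.
$$
Then $\|[u,v]\|\le2\pi/k\le\delta$. Since $w(\Omega,\Sigma)=-w(\Omega^*,\Sigma)=\pm1$, the winding number vanishes at every point, while $\bott(u,v)=\pm([L]-1)$ in $K^0(X)$.

Let $(u',v')$ be a continuous commuting family, and put $r=\max\{1/k,\ \|u-u'\|+\|v-v'\|\}$. We may assume that $r$ is less than a small absolute constant. Then $\bott(u',v')=\bott(u,v)$ by Lemma \ref{lemma_bott}(ii). Consider the open disk
$$
\mathcal O=\{\lambda\in\bT^2\colon|\lambda_1+1|^2+|\lambda_2+1|^2<r^2\},
$$
and let $\theta\colon C_0(\mathcal O)\to A=C(X,\mathrm M_n(\bC))$ be the functional calculus of $(u',v')$. A map $\bT^2\to\bC P^1$ of degree $\pm1$ is homotopic to one that is constant off $\mathcal O$. Hence $\theta_*$ sends a generator of $K_0(C_0(\mathcal O))$ to $[L]-1$.

We next deform $\theta$ into a bundle of small rank. Let $q=|u+\bone|^2+|v+\bone|^2$, and let $F$ be its spectral projection for $[0,16r^2]$. By the form of $u$ and $v$, the projection $F$ is continuous, with range $L^{\oplus k_1}\oplus\bC^{k_2}$ for some $k_1,k_2$. Let $P$ and $P'$ be the spectral projections of $|\Omega+\bone|$ and $|\Sigma+\bone|$ for $[0,16r]$. Both have rank at most $Crk$. On the subspaces of $\bC^k$ counted by $k_1$ and $k_2$, the operators $\bone-P$ and $\bone-P'$ have norm at most $1/4$, so $PP'$ is bounded below by $1/2$. All inner products between eigenvectors of $\Omega$ and of $\Sigma$ have modulus $k^{-1/2}$. Therefore
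\begin{equation}\label{eq_count}
k_j\le4\operatorname{Tr}(PP')=\frac{4\rank P\,\rank P'}{k}\le Cr^2k,\qquad j=1,2.
\end{equation}

Let $K=\theta(g)$, where $g\in C_0(\mathcal O)$ is strictly positive. A vector $\xi\in\ran K(x)$ satisfies $\|q^{1/2}\xi\|\le2r\|\xi\|$, and hence $\|(\bone-F)\xi\|\le\|\xi\|/2$. Thus $KFK\ge\frac34K^2$. For $0\le t\le1$, let $V_t$ be the partial isometry in the polar decomposition of $(F+(1-t)(\bone-F))K$. By Lemma \ref{lemma_polar}, $V_tK$ is a continuous path in $A$ and $V_t^*V_tK=K$. It follows that $V_t\theta(\cdot)V_t^*$ is a homotopy of homomorphisms from $\theta$ to a homomorphism into $FAF$.

Extend the latter to a unital homomorphism $C(S^2)\to FAF$. The sphere carries line bundles of every degree. Their images show that $[F]+j([L]-1)$ is the class of a vector bundle of rank $k_1+k_2$, for every $j\in\bZ$. For $j=k_2+1$ this class is $(k_1+k_2+1)[L]-1$. Its Chern class of index $k_1+k_2+1$ equals $c_1(L)^{k_1+k_2+1}$, and it must vanish. Hence $k_1+k_2\ge m$, and \eqref{eq_count} gives $r\ge c(m/k)^{1/2}$. For small $\delta$ the right-hand side exceeds $1/k$, so
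$$
\|u-u'\|+\|v-v'\|\ge c(m/k)^{1/2}\ge c'\min\{1,(d+1)^{1/2}\delta^{1/2}\}.\qed
$$

\section{Commuting approximants}\label{s_global}
We return to the sequences and notation of Subsection \ref{ss_calculus}. We first correct an almost multiplicative map that is close to a homomorphism on each open square. We then use the fillings to produce such a map.

\subsection{Patching homomorphisms over the grid}\hfill\newline

Let $\kappa_1\colon\bR\to\bR$ commute with integer translations, equal $0$ on $[0,1/3]$ and $1$ on $[2/3,1]$, and be affine on $[1/3,2/3]$. The Lipschitz map $\kappa=\kappa_1\times\kappa_1$ of $Y$ preserves each closed cell. It stretches the middle part $(1/3,2/3)^k$ of an open $k$-cell onto that cell, and sends the rest of the cell to its boundary.

For a closed ideal $J\subset D$, write $a\equiv b$ if $a\approx b$ and $a-b\in J$. The ideal is needed only for the induction; in the application, $J=D$.

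\begin{prp}\label{prop_patch}
Let $k\in\{0,1,2\}$, and let $\Phi\colon C(Y_k)\to D$ be almost multiplicative and exactly multiplicative modulo $J$. If $k=2$, assume also that there are homomorphisms $\theta_\sigma\colon C_0(Q_k)\to D$, indexed by the $k$-cells, such that
\begin{equation}\label{eq_cellwise}
\theta_\sigma(g)\equiv\Phi(g_\sigma)\quad\text{uniformly in $\sigma$, for each }g\in C_0(Q_k).
\end{equation}
Then there are unital homomorphisms $\Psi\colon C(Y_k)\to D$ with $\Psi(f)\equiv\Phi(f\circ\kappa^k)$ for all admissible $f$. If $k=2$ and all $\theta_\sigma$ are zero, then $\Psi(f)$ depends only on $f|_{Y_1}$.
\end{prp}
\begin{proof}
For $k\le1$, homomorphisms satisfying \eqref{eq_cellwise} always exist. If $k=0$, take the spectral projection of $\Phi(1_\sigma)$ for $(1/2,\infty)$. If $k=1$, let $g(t)=\exp(2\pi it)-1$, which generates $C_0(Q_1)$. The element $\bone+\Phi(g_\sigma)$ is asymptotically unitary, and is unitary modulo $J$. Take the functional calculus of its unitary part.

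\emph{Step 1: orthogonal ranges.} Let $\mathcal U\subset Y_k$ be the union of the copies of $(1/4,3/4)^k$ in the $k$-cells. Choose $\gamma,\gamma'\in C_c(Q_k)$ with values in $[0,1]$ such that $\gamma'=1$ on $(1/4,3/4)^k$ and $\gamma\gamma'=\gamma'$. Let $R$ be the row from Lemma \ref{lemma_rows}, and put $K=\diag\theta_\sigma(\gamma')$. The relations of that lemma are exact modulo $J$. We have $R^*R\equiv\diag\theta_\sigma(\gamma^2)$, so
$$
KR^*RK\ge K^2/2,\qquad KR^*RK\equiv K^2.
$$
Lemma \ref{lemma_polar}, with $x=RK$, gives a row $R'\equiv RK$ over $D$ with $R'^*R'=K^2$. For $f\in C_0(\mathcal U)$, let $f^\sigma$ be its restriction to $\sigma$, regarded as a function on $Q_k$, and put
$$
\psi(f)=R'\diag(\theta_\sigma(f^\sigma))R'^*.
$$
Since $K$ acts as a unit on the middle factor, $\psi\colon C_0(\mathcal U)\to D$ is a homomorphism. If $f$ is admissible, the functions $f^\sigma$ lie in a fixed compact subset of $C_0(Q_k)$, on which \eqref{eq_cellwise} is uniform. Lemma \ref{lemma_rows} then gives
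\begin{equation}\label{eq_psi}
\psi(f)\equiv\Phi(f)\quad\text{for admissible }f\in C_0(\mathcal U).
\end{equation}
If $k=0$, then $\mathcal U=Y_0$, and $\psi(1)$ is a projection close to $\bone$. So $\Psi=\psi$ is unital and proves the claim. We continue by induction on $k$.

\emph{Step 2: passage to the lower skeleton.} Let $\mathcal U_0\subset\mathcal U$ be the union of the middle parts of the $k$-cells, and let $p=\psi(1_{\mathcal U_0})\in D^{**}$. Choose an admissible $\chi\in C_0(\mathcal U)$ with $0\le\chi\le1$ and $\chi=1$ on $\mathcal U_0$. Put $r=(\bone-\psi(\chi))^{1/2}$ and
$$
\Phi_1(f)=\psi(\chi\cdot(f\circ\kappa))+r\,\Phi(f\circ\kappa)\,r,\qquad f\in C(Y_k).
$$
This is a u.c.p.\ map, and $\Phi_1(f)\equiv\Phi(f\circ\kappa)$ for admissible $f$, by \eqref{eq_psi}. Since $rp=0$, the range of $\Phi_1$ commutes with $p$. Moreover, $f\mapsto p\Phi_1(f)=\psi(1_{\mathcal U_0}\cdot(f\circ\kappa))$ is an exact homomorphism.

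Consider the $C^*$-algebra and the closed ideal
$$
D'=\{(\bone-p)a\colon a\in D,\ ap=pa\},\qquad J'=\{a\in J\colon ap=pa=0\}\subset D',
$$
and let $\equiv'$ be the associated relation. We will use the following observation. If $a,b\in D$ commute with $p$, $a\equiv b$ and $pa=pb$, then $(\bone-p)a\equiv'(\bone-p)b$.

First, it shows that $(\bone-p)\Phi_1$ is multiplicative in the sense of $\equiv'$. Second, suppose that an admissible $f$ vanishes on $Y_{k-1}$, so that $f\circ\kappa\in C_0(\mathcal U_0)$. The observation applies to $a=\Phi_1(f)$ and $b=\psi(f\circ\kappa)=pb$, and gives
\begin{equation}\label{eq_vanish}
(\bone-p)\Phi_1(f)\equiv'0.
\end{equation}

Define a positive unital extension operator $E\colon C(Y_{k-1})\to C(Y_k)$ as follows. At the center of a $k$-cell, $Eg$ takes the value of $g$ at a chosen vertex of that cell, and $Eg$ is affine on each segment from the center to the boundary. This operator preserves admissibility. Let
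$$
\Phi'\colon C(Y_{k-1})\to D',\qquad\Phi'(g)=(\bone-p)\Phi_1(Eg).
$$
By \eqref{eq_vanish}, $\Phi'(f|_{Y_{k-1}})\equiv'(\bone-p)\Phi_1(f)$ for admissible $f$. Hence $\Phi'$ is almost multiplicative, and multiplicative modulo $J'$.

\emph{Step 3: gluing.} The induction hypothesis, applied to $\Phi'$, $D'$ and $J'$, gives a unital homomorphism $\Psi'$ with $\Psi'(g)\equiv'\Phi'(g\circ\kappa^{k-1})$. Define
$$
\Psi(f)=\Psi'(f|_{Y_{k-1}})+p\,\Phi_1(f\circ\kappa^{k-1}).
$$
This is a unital homomorphism into $D^{**}$, and
$$
\Psi(f)-\Phi_1(f\circ\kappa^{k-1})=\Psi'(f|_{Y_{k-1}})-(\bone-p)\Phi_1(f\circ\kappa^{k-1})\equiv'0.
$$
Since $J'\subset J\subset D$, we conclude that $\Psi(f)\in D$ and $\Psi(f)\equiv\Phi(f\circ\kappa^k)$. If all $\theta_\sigma$ vanish, then $p=0$, which gives the last claim.
\end{proof}

\subsection{Proof of Theorem \ref{th_global}: the local model}\hfill\newline

Let $L=\lfloor N/100\rfloor$. We will show that, if $\eta\le\delta_0$ is small enough, there are commuting unitaries $u_1,v_1\in A$ with
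\begin{equation}\label{eq_goal}
\|u^jv^k-u_1^jv_1^k\|\le1/2,\qquad0\le j,k<L,
\end{equation}
whose joint spectrum lies in $Y_1$ if the fillings are empty. Since $N^2\|[u,v]\|\le\eta$, the theorem then follows from Lemma \ref{lemma_average}.

Suppose that no $\eta$ works, and take a sequence of counterexamples with $\eta\to0$. Passing to a subsequence, we may assume that the fillings are all empty either for every $\nu$ or for none. Apply Lemma \ref{lemma_dilation} with $\delta=\eta/N^2$ to obtain $U$, $V$, $S$ and $\Phi$. For each square $\sigma$, take the filling $(T_\sigma,\theta_\sigma)$ at its center, together with the corresponding $e$, $z$, $\iota_0$ and $b$.

Let $\cA$ be the $C^*$-algebra of bounded families $(a_{\nu,\sigma})$, with $a_{\nu,\sigma}$ in the $\nu$-th algebra $A$, modulo the families with $\max_\sigma\|a_{\nu,\sigma}\|\to0$. We denote classes in $\cA$, and in matrices over $\cA$, by $\langle\,\cdot\,\rangle$. The formula $\varphi(g)=\langle\Phi(g_\sigma)\rangle$ defines a homomorphism $\varphi\colon C_0(Q_2)\to\cA$. On $Q_2$ we use the coordinate
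$$
y=\pi\bigl((t_1-\tfrac12)+i(t_2-\tfrac12)\bigr),
$$
so that $(1/3,2/3)^2\subset\bD$ and $\overline\bD\subset Q_2$.

Let $g\in C_c([0,1))$, and denote the radial function $g(|y|)$ by $g$ as well. We claim that
\begin{equation}\label{eq_model}
\langle g(|z|)\rangle=\varphi(g),\qquad\langle zg(|z|)\rangle=\begin{pmatrix}0\\ \varphi(yg)\end{pmatrix},\qquad\langle e\,g(|z^*|)\rangle=\langle e\rangle\varphi(g)=\begin{pmatrix}0&0\\0&\varphi(g)\end{pmatrix}.
\end{equation}
Consider the self-adjoint matrix $\mathcal Z=\bigl(\begin{smallmatrix}0&z^*\\z&0\end{smallmatrix}\bigr)$. By \eqref{eq_dilation} and Lemma \ref{lemma_bott}(ii), $S$ intertwines $e$ and $\mathcal Z$ with their counterparts for $(U,V)$ up to an error $CN\delta^{1/2}\to0$, uniformly in $\sigma$. This asymptotic intertwining passes to the resolvents of $\mathcal Z$, and hence to $F(\mathcal Z)$ for every $F\in C_0(\bR)$. Take $F(t)=g(|t|)$ and $F(t)=tg(|t|)$. We see that $e$, $g(|z|)$, $zg(|z|)$ and $e\,g(|z^*|)$ are asymptotically equal to the images under $\Phi$ of their scalar counterparts on $Y$. By Lemma \ref{lemma_bott}(iii), the scalar counterparts of $z$ and $e$ satisfy
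$$
z=\begin{pmatrix}0\\y\end{pmatrix}+O(1/N),\qquad e=\diag(0,1)+O(1/N)\qquad\text{on }\sigma,
$$
and $|z|\ge1$ off $\sigma$ for large $N$. For scalars we also have $e\,g(|z^*|)=e\,g(|z|)$. This proves \eqref{eq_model}.

Let $B\subset\cA$ be the hereditary subalgebra generated by $\varphi(C_0(\bD))$. It has an approximate unit consisting of elements $\varphi(g)$ with $g$ as above. We realize its multiplier algebra $\mathcal M(B)$ in $p\cA^{**}p$, where $p=\varphi(1_\bD)$, and put $\hat y=\varphi(y1_\bD)\in\mathcal M(B)$.

\begin{lem}\label{lemma_normal}
There is a normal contraction $\hat T\in\hat y+B$ such that $F(\hat T)=\langle\theta_\sigma(F)\rangle$ for all $F\in C_0(\bD)$.
\end{lem}
\begin{proof}
By (F1) and \eqref{eq_model}, $\langle b\rangle=\binom{0}{b_0}$ with $b_0\in B$. Put $\hat T=\zeta(\hat y)+b_0$. Since $\zeta(y)-y\in C_0(\bD)$, we have $\hat T\in\hat y+B$. Write $t=\langle T_\sigma\rangle=\binom{t_1}{t_2}$. From \eqref{eq_model} and the identity $e\,g(|z^*|)\zeta(z)=\zeta(z)g(|z|)$, we get
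\begin{equation}\label{eq_action}
\langle\iota_0\rangle a=\begin{pmatrix}0\\a\end{pmatrix},\qquad ta=\begin{pmatrix}0\\ \hat Ta\end{pmatrix},\qquad at_2=a\hat T,
\end{equation}
first for $a=\varphi(g)$ and then for all $a\in B$.

By (F2), $a_0:=\langle\theta_\sigma(h)\rangle=\bone-t^*t$. By (F1), $a_0\varphi(g)=a_0$ if $g=1$ on $[0,1/2]$. So $a_0\in B$, and $\langle\theta_\sigma(yh)\rangle\in B$ because $B$ is hereditary. The lower right entry of the second relation in (F2) reads $\langle e_{22}\rangle-t_2t_2^*=a_0$. Now \eqref{eq_action} gives
$$
a(p-\hat T^*\hat T)a'=aa_0a'=a(p-\hat T\hat T^*)a',\qquad a,a'\in B.
$$
Thus $\hat T$ is a normal contraction with $h(\hat T)=a_0$. The third relation in (F2) gives $\hat Ta_0=\langle\theta_\sigma(yh)\rangle$. Since $h$ and $yh$ generate $C_0(\bD)$, the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{th_global}: inserting the fillings}\hfill\newline

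For $f\in C(\overline{Q_2})$, put $\Delta_0(f)=f(\hat T)-f(\hat y)$, where the functional calculus is taken in $\mathcal M(B)$. By Lemma \ref{lemma_normal}, $\Delta_0(f)\in B$. Therefore
$$
\varphi'(f)=(\bone-p)\varphi(f)+f(\hat T)=\varphi(f)+\Delta_0(f)
$$
defines a homomorphism $\varphi'\colon C_0(Q_2)\to\cA$. By the Choi--Effros theorem \cite{CE}, a completely positive contraction from a separable nuclear $C^*$-algebra into a quotient has a completely positive contractive lift. Let $\varphi'_\sigma\colon C_0(Q_2)\to A$ be the components of such a lift.

Choose $\chi,\gamma\in C_c(Q_2)$ with values in $[0,1]$ such that $\chi=1$ on $\bD$ and $\gamma\chi=\chi$. Let $R=(\Phi(\gamma_\sigma))_\sigma$. For $f\in C(Y)$, with restrictions $f^\sigma\in C(\overline{Q_2})$ to the closed squares, define
\begin{align*}
\tilde\Phi(f)&=\Phi\Bigl(\bigl(1-\sum\chi_\sigma\bigr)f\Bigr)+R\diag\bigl(\varphi'_\sigma(\chi f^\sigma)\bigr)R^*,\\
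\Delta(f)&=\diag\bigl(\varphi'_\sigma(\chi f^\sigma)-\Phi(\chi_\sigma f)\bigr).
\end{align*}
The map $\tilde\Phi$ is completely positive. By Lemma \ref{lemma_rows},
\begin{equation}\label{eq_tilde}
\tilde\Phi(f)\approx\Phi(f)+R\Delta(f)R^*\quad\text{for admissible }f.
\end{equation}

For fixed $f,g\in C(\overline{Q_2})$, we have $\Delta_0(\chi f)=\Delta_0(f)$, and $\varphi(\gamma f)$ acts on $B$ as $f(\hat y)$. Hence $\varphi(\gamma)$ acts as a unit on $\Delta_0(f)$, and
$$
\Delta_0(fg)=\varphi(\gamma f)\Delta_0(g)+\Delta_0(f)\varphi(\gamma g)+\Delta_0(f)\Delta_0(g).
$$
Since $\Delta_0$ annihilates constants, $\|\Delta_0(f)\|$ is at most twice the oscillation of $f$.

These relations in $\cA$ are asymptotic relations for the lifts, and they are uniform on compact subsets of $C(\overline{Q_2})$. The restrictions $f^\sigma$ of an admissible function lie in such a subset. Let $\osc f$ denote the largest oscillation of $f$ on a closed square. For admissible $f,g$, we obtain $R^*R\Delta(g)\approx\Delta(g)$, the bound $\|\Delta(f)\|\le2\osc f+o(1)$, and
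$$
\Delta(fg)\approx(\diag\Phi(f))\Delta(g)+\Delta(f)\diag\Phi(g)+\Delta(f)\Delta(g).
$$
Together with \eqref{eq_tilde} and Lemma \ref{lemma_rows}, this gives $\tilde\Phi(f)\tilde\Phi(g)\approx\tilde\Phi(fg)$ and
\begin{equation}\label{eq_displacement}
\|\tilde\Phi(f)-\Phi(f)\|\le2\osc f+o(1).
\end{equation}
For $F\in C_0(\bD)$ we have $\varphi'(F)=F(\hat T)\in B$. So Lemma \ref{lemma_normal} gives, uniformly in $\sigma$,
\begin{equation}\label{eq_exact}
\tilde\Phi(F_\sigma)=\Phi(\gamma_\sigma)\varphi'_\sigma(F)\Phi(\gamma_\sigma)\approx\theta_\sigma(F).
\end{equation}
Finally, $\tilde\Phi(1)\approx\bone$. We make $\tilde\Phi$ unital by multiplying it on both sides by $\tilde\Phi(1)^{-1/2}$, which does not affect the asymptotic relations.

\subsection{Proof of Theorem \ref{th_global}: the commuting pair}\hfill\newline

The map $f\mapsto\tilde\Phi(f\circ\kappa)$ is almost multiplicative. If $g\in C_0(Q_2)$, then $g\circ\kappa\in C_0(\bD)$. By \eqref{eq_exact}, this map satisfies \eqref{eq_cellwise} with the homomorphisms $g\mapsto\theta_\sigma(g\circ\kappa)$ and with $J=D=A$. Proposition \ref{prop_patch} gives unital homomorphisms $\Psi\colon C(Y)\to A$ with $\Psi(f)\approx\tilde\Phi(f\circ\kappa^3)$. Since $\kappa$ preserves the closed squares, $\|f\circ\kappa^3-f\|_\infty\le\osc f$. By \eqref{eq_displacement},
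$$
\|\Psi(f)-\Phi(f)\|\le3\osc f+o(1)\quad\text{for admissible }f.
$$

We apply this to the characters $f_{jk}(t)=\exp(2\pi i(jt_1+kt_2)/N)$ with $0\le j,k<L$. They have a common Lipschitz constant, and $\osc f_{jk}\le4\pi/100$. By \eqref{eq_dilation}, $\|\Phi(f_{jk})-u^jv^k\|\le CN\delta^{1/2}\to0$. The unitaries $u_1=\Psi(f_{10})$ and $v_1=\Psi(f_{01})$ commute and satisfy
$$
\max_{0\le j,k<L}\|u^jv^k-u_1^jv_1^k\|\le\frac{12\pi}{100}+o(1)<\frac12
$$
for large $\nu$. If the fillings are empty, their joint spectrum lies in $Y_1$, by the last claim of Proposition \ref{prop_patch}. Thus \eqref{eq_goal} holds, contrary to the choice of the sequence. This proves Theorem \ref{th_global}.\qed

\appendix
\section{Normal contractions with constrained defect}\label{appendix}

Recall from \eqref{eq_N} that $\cN(m,l)$ consists of the normal contractions on $\bC^m\oplus\bC^l$ whose defect space $\ran(\bone-t^*t)$ lies in $\bC^m$.

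\begin{lem}\label{lemma_connectivity}
The space $\cN(m,0)$ is contractible, and $\cN(m,l)$ is $2m$-connected for every $l$.
\end{lem}
\begin{proof}
The first space contracts by scaling. Let $l\ge1$, and let $\cN_0=\cN(m,0)\oplus\bone_l$, a contractible subset of $\cN=\cN(m,l)$.

Call a semialgebraic set \emph{$q$-paved} if it has a finite filtration by relatively closed semialgebraic subsets whose successive differences are homeomorphic to Euclidean spaces of dimension at least $q$. The product of a $q$-paved set and a $q'$-paved set is $(q+q')$-paved. A set is $q$-paved if it has a finite closed semialgebraic filtration with $q$-paved differences. Flag manifolds are $0$-paved by Schubert cells. Over each such cell, the echelon form and the Gram--Schmidt process give a semialgebraic orthonormal frame adapted to the flag.

We show in three steps that $\cN\setminus\cN_0$ is $(2m+1)$-paved.

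First, regard $\U(j-1)\subset\U(j)$ as the stabilizer of the last basis vector. Every other unit vector is the image of that vector under a unique complex reflection. Hence
$$
\U(j)\setminus\U(j-1)\cong(S^{2j-1}\setminus\{\mathrm{pt}\})\times\U(j-1)
$$
semialgebraically. By induction, $\U(j)$ is $0$-paved and $\U(j+l)\setminus\U(j)$ is $(2j+1)$-paved.

Second, the normal $r\times r$ matrices form a $2r$-paved set. Indeed, filter them by the number $k$ of distinct eigenvalues of the real part. For fixed $k$, the multiplicities $r_1,\dots,r_k$ are locally constant. Such a matrix is determined by $k$ increasing real eigenvalues, the corresponding flag, and a Hermitian matrix on each eigenspace, namely the imaginary part. Over a Schubert cell of flags, these data form a Euclidean space of dimension at least $\sum_j(1+r_j^2)\ge2r$. The normal matrices of norm less than one are also $2r$-paved, by the semialgebraic homeomorphism $t\mapsto t(\bone-t^*t)^{-1/2}$.

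Third, filter $\cN\setminus\cN_0$ by the dimension $r$ of the defect space. An element with given $r$ is determined by an $r$-dimensional subspace of $\bC^m$, a normal operator of norm less than one on it, and a unitary on its orthogonal complement that is not the identity on $\bC^l$. Over a Schubert cell of the Grassmannian, these data form the product of the cell, a $2r$-paved set, and $\U(m-r+l)\setminus\U(m-r)$. Since $2r+2(m-r)+1=2m+1$, the claim follows.

We thus have a filtration $\cN_0\subset\cN_1\subset\dots\subset\cN$ by compact semialgebraic sets in which each $\cN_j\setminus\cN_{j-1}$ is a Euclidean space of dimension greater than $2m$. A map into $\cN_j$ from a sphere of dimension at most $2m$ can be deformed, by general position, to miss the origin of this Euclidean space. It can then be pushed radially out of any ball, and hence into any neighborhood of $\cN_{j-1}$. The pair $(\cN_j,\cN_{j-1})$ is triangulable, so some such neighborhood deformation retracts onto $\cN_{j-1}$. Repeating this, we deform the map into $\cN_0$, where it is null-homotopic.
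\end{proof}

\end{document}
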